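\documentclass{llncs}
\usepackage{amsmath,amssymb}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\aext}{\operatorname{ae}}
\newcommand{\slope}{\operatorname{slope}}
\newcommand{\ip}[2]{\langle #1,\,#2\rangle}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Lipschitz Extension from Finite Sets\\ Costs More than $\sqrt{\log n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
Consider the problem of extending a Lipschitz map with values in a Banach space from an $n$-point subset of a metric space to the whole space. Let $\aext(n)$ be the worst-case factor lost in the Lipschitz constant. Lee and Naor proved $\aext(n)=O(\log n/\log\log n)$. The best lower bound, due to Naor and Rabani, is $\Omega(\sqrt{\log n})$, and its exponent has not moved since the work of Johnson and Lindenstrauss in 1984. We show that $1/2$ is not the right exponent, by constructing an instance with $\aext(n)\ge(\log n)^{4/7-o(1)}$.The proof treats an extension as an oblivious rule, and has parallels with the ports-and-balls argument by which Goyal, Olver and Shepherd separated oblivious from dynamic routing.
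\end{abstract}

\section{Introduction}

A real-valued Lipschitz function on a subset of a metric space always extends to the whole space with the same Lipschitz constant~\cite{McShane}. For vector-valued maps this is false, and the size of the loss is a basic question of metric geometry. Let $\aext(n)$ be the infimum of the numbers $K$ with the following property. For every metric space $Y$, every $X\subseteq Y$ with $|X|\le n$, and every Banach space $Z$, each $1$-Lipschitz map $X\to Z$ has a $K$-Lipschitz extension $Y\to Z$.

The two situations correspond to two models familiar from routing. In the \emph{dynamic} model we see a real function on $X$ first, and then extend it in any way we like. In the \emph{oblivious} model we must fix in advance, for each point $y$, a linear combination of the values on $X$ that will serve as the value at $y$. We write $\ip{\mu}{f}=\sum_x\mu(x)f(x)$ and call the points of $X$ \emph{terminals}.

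\begin{definition}\label{def:rule}
Let $(Y,d)$ be a finite metric space and $X\subseteq Y$. A \emph{$K$-rule} assigns to each $y\in Y$ a signed measure $\mu_y$ on $X$ of total mass $1$, with $\mu_x=\delta_x$ for $x\in X$, such that
\[
 |\ip{\mu_y-\mu_{y'}}{f}|\le K\,d(y,y')
\]
for all $y,y'\in Y$ and all $1$-Lipschitz $f:X\to\R$.
\end{definition}

If $\aext(|X|)<K$, then a $K$-rule exists. Indeed, let $Z$ be the space of signed measures on $X$ of total mass $0$, with norm $\|\nu\|=\max\{\ip{\nu}{f}: f\text{ is $1$-Lipschitz}\}$. Fix $x_0\in X$, extend the $1$-Lipschitz map $x\mapsto\delta_x-\delta_{x_0}$ to $Y$, and add $\delta_{x_0}$ to each value.

The known bounds are
\begin{equation}\label{eq:known}
 \Omega\big(\sqrt{\log n}\big)\ \le\ \aext(n)\ \le\ O\Big(\frac{\log n}{\log\log n}\Big).
\end{equation}
The upper bound is due to Lee and Naor~\cite{LN}, and improves the $O(\log n)$ bound of Johnson, Lindenstrauss and Schechtman~\cite{JLS}. Johnson and Lindenstrauss~\cite{JL} proved a lower bound of $\Omega(\sqrt{\log n/\log\log n})$, and Naor and Rabani~\cite{NR} removed the $\log\log n$. For the special targets that govern vertex cut sparsifiers, Naor~\cite{Naor} recently obtained an upper bound of $O(\sqrt{\log n})$. It has remained open whether $1/2$ is the correct exponent in general.

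\paragraph{Our Results.} We show that it is not.

\begin{theorem}\label{thm:main}
There is a constant $c>0$ such that for all large $n$,
\[
 \aext(n)\ \ge\ c\,\frac{(\log n)^{4/7}}{(\log\log n)^{7}}.
\]
\end{theorem}

We do not determine the true exponent, which is now known to lie between $4/7$ and $1$. Section~\ref{sec:cons} gives two short consequences, one for doubling spaces and one for relaxations of the $0$-extension problem.

\paragraph{Discussion.} The proof has parallels with that of Goyal, Olver and Shepherd~\cite{GOS}, who proved a logarithmic gap between oblivious and dynamic routing in robust network design. They attach an expensive \emph{port} edge to each node of an expander. They then cut the flows of an oblivious template at a threshold, into a bought part and a rented excess. A count inside balls shows that the bought capacity is of little use to a typical terminal, which must therefore either pay for a port or travel far.

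We set up a similar dilemma for an extension rule. Our graph also has a port at every node. We also cut at a threshold, though on the dual side: we cap the test functions $f$, and show that the excess is negligible on a typical edge. The count inside balls becomes a count of walks, which shows that a short trip is of little use for changing a capped test function. No theorem of~\cite{GOS} is used as a black box.

An expander with a private terminal behind each port is the instance of C\u{a}linescu, Karloff and Rabani~\cite{CKR} for $0$-extension. Naor and Rabani~\cite{NR} analysed it against signed measures, and theirs is the work closest to ours. In that instance the ports force a rule to average, and averaging is punished only by the distance it moves the mass. Balancing the two costs gives $\sqrt{\log n}$. We use a lamplighter graph, in which the averaging that is forced changes from node to node. The rule then also pays for keeping its averages consistent along edges.

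\paragraph{Relation to $0$-extension.} In $0$-extension each point must be sent to a single terminal. There the exponent $1/2$ has already been passed. Schwartz and Tur~\cite{ST} obtained an integrality gap of $\Omega(\log^{2/3}n)$ for the metric relaxation, and Chen and Zhu~\cite{CZ} obtained $\Omega(\log^{1-\varepsilon}n)$ for the earthmover relaxation. Such results do not bound $\aext(n)$, because a rule may spread its mass over many terminals and may use negative weights. We do borrow from~\cite{ST} the use of random lifts with two edge lengths.

\section{A gap example}

\subsection{An extension instance}\label{sec:instance}

Let $r$ be a large integer, and put
\[
 h=r^2,\quad \lambda=(\ln h)^2,\quad \Delta=h^{10},\quad
 a=h^{-1/7},\quad L=h^{3/7},\quad K=\frac{h^{4/7}}{\lambda^3}.
\]
Asymptotic notation refers to $r\to\infty$. We will often use
\begin{equation}\label{eq:params}
 Ka/L=\lambda^{-3}\qquad\text{and}\qquad KL=h/\lambda^3 .
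\end{equation}
The instance is built in four steps.

\paragraph{Depths.} Form a multigraph on $\{0,\dots,r\}$ with $m_i=\lceil r/(i+1)\rceil$ parallel edges between $i$ and $i+1$, for $0\le i<r$. Each edge gives two \emph{darts}, one leaving each end, and each is the reverse of the other. Add $r-1$ further darts leaving $r$, each its own reverse. Let $\Omega$ be the set of darts, and let $q(\omega)$ be the node that $\omega$ leaves. Exactly $r$ darts leave $0$, and exactly $r$ leave $r$. Since $|\Omega|=O(r\ln r)$, we have
\[
 p:=r/|\Omega|\ \ge\ 1/\lambda .
\]
Let $P$ be the Markov chain that moves from $i$ along a uniformly random dart leaving $i$. It is reversible with respect to the dart counts.

\paragraph{The base.} By a theorem of Erd\H{o}s and Sachs~\cite{ES}, there is a simple $\Delta$-regular graph $\Gamma$ of girth at least $3h$ with at most $4\Delta^{3h}$ nodes. Orient its edges. For each edge $\gamma\gamma'$ and each $j\in\{1,\dots,h\}$, choose a permutation $\sigma_j^{\gamma\gamma'}$ of $\Omega$ of the form $\alpha'\circ\mathrm{rev}\circ\alpha$. Here $\mathrm{rev}$ reverses darts, and $\alpha,\alpha'$ are permutations that preserve $q$. The choice is fixed in Lemma~\ref{lem:good} below.

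The \emph{base} $B$ has node set $V(\Gamma)\times\Omega^h$. For each edge $\gamma\gamma'$ it joins $(\gamma,\omega)$ to $(\gamma',\omega')$, where $\omega'_j=\sigma_j^{\gamma\gamma'}(\omega_j)$ for all $j$. It is a lift of $\Gamma$, so it is $\Delta$-regular and has girth at least $3h$. Write $d_B$ for its distance.

The indices $j$ are called \emph{lamps}. The \emph{depth} of lamp $j$ at $v=(\gamma,\omega)$ is $q_j(v)=q(\omega_j)$. It changes by at most $1$ along an edge. If $q_j(v)=0$, then $v$ is a \emph{site} of lamp $j$. Put $I_i(v)=\{j:q_j(v)=i\}$. Writing $\E_v$ for the average over all nodes of $B$, we have
\begin{equation}\label{eq:ph}
 \E_v|I_0(v)|=\E_v|I_r(v)|=ph\ \ge\ h/\lambda .
\end{equation}

\paragraph{The lamplighter graph.} Let $\Sigma=\{-1,1\}^h$, with all-ones vector $\one$. The graph $G$ has node set $W=V(B)\times\Sigma$ and two kinds of edges.
\begin{itemize}
\item A \emph{base edge} of length $1$ joins $(v,z)$ to $(v',z)$ whenever $v\sim v'$ in $B$.
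\item A \emph{switch edge} of length $a$ joins $(v,z)$ to $(v,z')$ whenever $z'$ is obtained from $z$ by negating one coordinate $j\in I_0(v)$.
\end{itemize}
The set $\{v\}\times\Sigma$ is the \emph{fibre} over $v$. Let $d$ be the shortest-path distance in $G$, truncated at $2h$. It is finite even if $G$ is disconnected.

\paragraph{The ports.} Attach to each $w\in W$ a new terminal $t_w$ by a port of length $L$. Thus $d(t_w,w')=L+d(w,w')$, and $d(t_w,t_{w'})=2L+d(w,w')$ for $w\ne w'$. Let $X$ be the set of terminals, and $Y=W\cup X$.

\medskip
It remains to choose the permutations. Define
\[
 J(i,i+1)=r/m_i,\qquad J(i+1,i)=-r/m_i,\qquad J(r,r)=0 .
\]
Then $J$ is antisymmetric, and $|J(i,i')|\le\min(i+1,r)$. It describes a flow from depth $0$ to depth $r$, in the sense that
\begin{equation}\label{eq:flow}
 \sum_{i'}P(i,i')J(i,i')=
 \begin{cases}1& i=0,\\ -1& i=r,\\ 0&\text{otherwise.}\end{cases}
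\end{equation}
For $v\sim v'$ and $z\in\Sigma$, put
\[
 S_{vv'}(z)=\sum_{j=1}^h J\big(q_j(v),q_j(v')\big)\,z_j,
 \qquad
 D_v(z)=\sum_{j\in I_0(v)}z_j-\sum_{j\in I_r(v)}z_j .
\]
Let $C_{vv'}(z)$ be $S_{vv'}(z)$ capped to the interval $[-\lambda h,\lambda h]$. Note that $C_{v'v}=-C_{vv'}$. Call a node $v$ of $B$ \emph{good} if it has the following two properties, and \emph{bad} otherwise.
\begin{enumerate}
\item[(a)] For all $z\in\Sigma$, we have $\big|\frac1\Delta\sum_{v'\sim v}C_{vv'}(z)-D_v(z)\big|\le h^{-2}$.
\item[(b)] Let $T\ge1$ and $1\le s\le r$ be integers with $s^2\ge\lambda T$. Then each walk of at most $T$ steps from $v$ visits sites of at most $\lambda T^2/s^2$ lamps $j$ with $q_j(v)\ge s$.
\end{enumerate}
Property (a) says that capping does not disturb the conservation law~\eqref{eq:flow}. Property (b) says that a short trip reaches few deep lamps.

\begin{lemma}\label{lem:good}
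The permutations can be chosen so that at most an $h^{-5}$ fraction of the nodes of $B$ are bad.
\end{lemma}

A random choice works; the calculation is in the appendix. We fix such a choice, and prove the following.

\begin{theorem}\label{thm:gap}
For large $r$, the pair $X\subseteq Y$ has no $K$-rule.
\end{theorem}

This implies Theorem~\ref{thm:main}. We have $|X|\le4\Delta^{3h}|\Omega|^h2^h=e^{O(h\ln h)}$. Given $n$, we may therefore choose $r$ so that $|X|\le n$ and $h=\Theta(\log n/\log\log n)$. Then $\aext(n)\ge K=h^{4/7}/(\ln h)^6$.

\subsection{A solution for the dynamic model}\label{sec:dynamic}

A single real function extends at no loss. If $g$ is $\Lambda$-Lipschitz on a subset $A$ of a metric space, then
\begin{equation}\label{eq:mcshane}
 y\ \longmapsto\ \min_{x\in A}\big(g(x)+\Lambda\,d(x,y)\big)
\end{equation}
is a $\Lambda$-Lipschitz extension of $g$~\cite{McShane}. So the dynamic model has cost $1$ on our instance. We also use~\eqref{eq:mcshane} to produce test functions.

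For $f:W\to\R$, let $\slope(f)$ be the maximum, over the edges $ww'$ of $G$, of $|f(w)-f(w')|$ divided by the length of the edge. Let $\mathcal F_v$ be the space of functions on $W$ that vanish at every $(u,z)$ with $d_B(u,v)\ge h$. The ball of radius $h$ around $v$ is a $\Delta$-regular tree. So from any node of $G$, this zero set can be reached by at most $h$ base edges. Hence $\slope$ is a norm on $\mathcal F_v$, and
\begin{equation}\label{eq:sup}
 |f|\le h\cdot\slope(f)\qquad\text{for } f\in\mathcal F_v .
\end{equation}

\begin{lemma}\label{lem:extend}
Let $v'$ be $v$ or a neighbour of $v$, and let $g$ be a function on $A=\{v,v'\}\times\Sigma$ with $|g|\le\Lambda(h-1)$. Suppose that $|g(w)-g(w')|\le\Lambda\ell$ whenever $w,w'\in A$ are joined by a path of length $\ell$ in $G$. Then $g$ extends to some $f\in\mathcal F_v\cap\mathcal F_{v'}$ with $\slope(f)\le\Lambda$.
\end{lemma}
\begin{proof}
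Set $g=0$ at every $(u,z)$ with $d_B(u,v)\ge h$ or $d_B(u,v')\ge h$. A path from $A$ to such a node has length at least $h-1$, so $g$ remains $\Lambda$-Lipschitz for the path distance. Now apply~\eqref{eq:mcshane} in each component of $G$. \qed
\end{proof}

\subsection{Pay at the port or travel: what a rule must do}\label{sec:rule}

We first explain the choice of parameters by trying some natural rules. This paragraph is only a guide; it ignores logarithms and is not used in the proof. Sending each node to its own terminal stretches switch edges by $L/a=h^{4/7}$. So a rule should average over the states of lamps at depth $0$. Averaging over all lamps, or over the whole base, moves mass a distance $h$ and stretches ports by $h/L=h^{4/7}$. The remaining option is to average over the lamps of depth below some $s$. Then about $h/s$ lamps change status along each base edge. Switching them costs $ah/s$, and travelling to their sites costs about $\min(s^2,\sqrt{sh})$. The best choice is $s=h^{2/7}$, and it costs $h^{4/7}$ again.

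We now turn to an arbitrary rule. Suppose for a contradiction that a $K$-rule $(\mu_y)$ exists. Identify $t_w$ with $w$, so that the measures $\mu_y$ and the test functions live on $W$. Call $f:W\to\R$ \emph{admissible} if
\[
 |f|\le L,\qquad\text{or}\qquad |f|\le h\ \text{ and }\ \slope(f)\le1 .
\]
In both cases $f$ is $1$-Lipschitz as a function on $X$. By~\eqref{eq:sup}, every $f\in\mathcal F_v$ of slope at most $1$ is admissible.

For each $z'\in\Sigma$, the map $(v,z)\mapsto(v,z'z)$, with the product taken coordinatewise, induces an isometry of $Y$ that preserves $X$. The set of $K$-rules is convex and invariant under these isometries. After averaging, we may assume that $\mu_{(v,z)}$ is the image of $\mu_v:=\mu_{(v,\one)}$ under multiplication by $z$.

Apply Definition~\ref{def:rule} to base edges and to ports. For every admissible $f$ we get
\begin{align}
 |\ip{\mu_v-\mu_{v'}}{f}|&\le K\qquad\text{for } v\sim v', \label{eq:edge}\\
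 |\ip{\mu_v}{f}-f(v,\one)|&\le KL. \label{eq:port}
\end{align}
Taking $f=L\operatorname{sign}(\mu_v)$ in~\eqref{eq:port} shows that $\|\mu_v\|_1\le K+1$.

Next let $j\in I_0(v)$ and $b:V(B)\to[-1,1]$. The function $(u,z)\mapsto Lz_jb(u)$ is admissible, and it changes sign when lamp $j$ is switched. The switch edge of lamp $j$ at $(v,\one)$ therefore gives
\begin{equation}\label{eq:switch}
 |\ip{\mu_v}{z_jb(u)}|\le \frac{Ka}{2L}=\frac1{2\lambda^3}.
\end{equation}

The port inequality~\eqref{eq:port} lets $\mu_v$ move a distance $KL$ in the base. The next lemma shows that, as far as functions in $\mathcal F_v$ can tell, it moves only a distance $O(K)$. Define
\[
 N_v=\max\big\{\ip{\mu_v}{f}:\ f\in\mathcal F_v,\ \slope(f)\le1,\ f=0\text{ on the fibre over }v\big\}.
\]

\begin{lemma}\label{lem:local}
We have $N_v\le KL$ for every $v$, and $\E_vN_v\le2K$.
\end{lemma}
\begin{proof}
The first claim follows from~\eqref{eq:port}. For the second, let $f_v$ attain $N_v$. The nodes at distance between $1$ and $h$ from $v$ form $\Delta$ branches, one through each neighbour, and no edge joins two branches. For $v'\sim v$, obtain $f_{vv'}$ from $f_v$ by setting it to zero over the branch through $v'$. Since $f_v$ vanishes over $v$ and at distance $h$ from $v$, we have $\slope(f_{vv'})\le1$. Also
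\[
 \sum_{v'\sim v}f_{vv'}=(\Delta-1)f_v .
\]
By~\eqref{eq:edge}, $\ip{\mu_v}{f_{vv'}}\le K+\ip{\mu_{v'}}{f_{vv'}}$. Summing over $v'$ and averaging over $v$ gives
\[
 (\Delta-1)\,\E_vN_v\ \le\ \Delta K+\E_{v'}\ip{\mu_{v'}}{F_{v'}},
 \qquad\text{where } F_{v'}=\sum_{v\sim v'}f_{vv'} .
\]
Fix $v'$. The summand $f_{vv'}$ is supported over those nodes in the branch of $v'$ through $v$ that are at distance between $2$ and $h$ from $v'$. As the girth is at least $3h$, these supports are disjoint and non-adjacent for different $v$. So $F_{v'}$ has slope at most $1$, is bounded by $h$, and vanishes at $(v',\one)$. By~\eqref{eq:port}, $\ip{\mu_{v'}}{F_{v'}}\le KL$. Hence
\[
 \E_vN_v\le K\,\frac{\Delta+L}{\Delta-1}\le2K. \tag*{\qed}
\]
\end{proof}

This allows us to replace $\mu_v$ by a measure on its own fibre.

\begin{proposition}\label{prop:fibre}
For each $v$ there is a signed measure $\nu_v$ on $\Sigma$ such that $\|\nu_v\|_1\le h^2$ and
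\begin{equation}\label{eq:fibre}
 |\ip{\mu_v}{f}-\ip{\nu_v}{f(v,\cdot)}|\le N_v\slope(f)\qquad\text{for all } f\in\mathcal F_v .
\end{equation}
\end{proposition}
\begin{proof}
On the subspace of $\mathcal F_v$ consisting of the functions that vanish on the fibre over $v$, the functional $\mu_v$ has norm $N_v$. By the Hahn--Banach theorem, this restriction extends to a functional $\phi$ on $\mathcal F_v$ of norm $N_v$. Then $\mu_v-\phi$ vanishes on the subspace, so its value at $f$ depends only on $f(v,\cdot)$. This defines $\nu_v$ and proves~\eqref{eq:fibre}.

Let $f$ equal $\operatorname{sign}(\nu_v)$ on the fibre over $v$, and $0$ elsewhere. Its slope is at most $2/a$. So~\eqref{eq:fibre} gives $\|\nu_v\|_1\le K+1+2KL/a\le h^2$. \qed
\end{proof}

\subsection{Capped flows: a $(\log n)^{4/7-o(1)}$ gap}\label{sec:main}

We estimate $\E_v\ip{\nu_v}{D_v}$ in two ways. The switch edges and the ports show that it is large in absolute value. The base edges show that it is small.

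The first estimate says that the rule forgets the lamps at depth $0$ and remembers those at depth $r$.

\begin{lemma}\label{lem:ends}
$\E_v\ip{\nu_v}{D_v}\le-(1-o(1))\,ph$.
\end{lemma}
\begin{proof}
Write $D_v=g^0_v-g^r_v$, where $g^i_v(z)=\sum_{j\in I_i(v)}z_j$.

For the first term, let $b(u)=\max(0,1-d_B(u,v)/h)$ and $f(u,z)=b(u)g^0_v(z)$. Then $f\in\mathcal F_v$ and $f(v,\cdot)=g_v^0$. This function changes by at most $1$ along a base edge and by at most $2$ along a switch edge, so $\slope(f)\le2/a$. By~\eqref{eq:switch} and~\eqref{eq:fibre},
\[
 |\ip{\nu_v}{g^0_v}|\le\frac{|I_0(v)|}{2\lambda^3}+\frac{2N_v}{a}.
\]
By~\eqref{eq:ph} and Lemma~\ref{lem:local}, the average of the right-hand side is at most $ph/(2\lambda^3)+4h^{5/7}=o(ph)$.

For the second term, suppose that $v$ is good. Take a path of length $\ell$ in $G$ from $(v,z)$ to $(v,z')$. We claim that
\[
 |g^r_v(z)-g^r_v(z')|\le2\lambda\ell .
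\]
If $\ell\ge h/\lambda$, this holds because $|g_v^r|\le h$. Otherwise the path has $T\le\ell<r^2/\lambda$ base edges. If $T=0$, it switches no lamp of $I_r(v)$. If $T\ge1$, then by (b) with $s=r$ it switches at most $\lambda T^2/h\le T$ of them. This proves the claim.

By Lemma~\ref{lem:extend}, $g^r_v$ extends from the fibre over $v$ to some $f\in\mathcal F_v$ of slope at most $2\lambda$. Since $f(v,\one)=|I_r(v)|$, inequalities~\eqref{eq:port} and~\eqref{eq:fibre} give
\[
 \ip{\nu_v}{g^r_v}\ \ge\ |I_r(v)|-2\lambda KL-2\lambda N_v\ \ge\ |I_r(v)|-4h/\lambda^2 .
\]
If $v$ is bad, we still have $\ip{\nu_v}{g_v^r}\ge-h^3\ge|I_r(v)|-2h^3$. Using Lemma~\ref{lem:good} and~\eqref{eq:ph}, we conclude that
\[
 \E_v\ip{\nu_v}{g^r_v}\ \ge\ ph-4h/\lambda^2-2h^{-2}=(1-o(1))\,ph. \tag*{\qed}
\]
\end{proof}

For the second estimate we need the capped functions to vary slowly. Shallow lamps have small coefficients, and deep lamps are hard to reach by a short trip. The cap takes care of long trips.

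\begin{lemma}\label{lem:cap}
Let $v$ be good and $v'\sim v$. Suppose that a path of length $\ell$ in $G$ joins $(u,z)$ to $(u',z')$, where $u,u'\in\{v,v'\}$. Then
\[
 |C_{vv'}(z)-C_{vv'}(z')|\le2\lambda h^{3/7}\,\ell .
\]
\end{lemma}
\begin{proof}
Put $R=h^{4/7}$. If $\ell\ge R$, the claim follows from $|C_{vv'}|\le\lambda h$. So assume that $\ell<R$. Capping does not increase differences, so it suffices to bound the change in $S_{vv'}$. The coefficient of $z_j$ in $S_{vv'}$ has absolute value at most $q_j(v)+1$. Let $\tau=\lceil\sqrt{2\lambda R}\,\rceil$.

The path has at most $\ell/a$ switch edges. Hence the lamps with $q_j(v)<\tau$ change $S_{vv'}$ by at most $2\tau\ell/a$ in total.

A lamp with $q_j(v)\ge\tau$ has no site at $v$ or $v'$. If any such lamp is switched, then the path uses a base edge, and so $\ell\ge1$. Project the path to $B$, and put the edge $vv'$ in front of it if $u=v'$. This gives a walk from $v$ with at most $T=\lfloor\ell\rfloor+1\le2\ell\le2R$ steps.

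Let $s\le r$ run through $\tau,2\tau,4\tau,\dots$. Each such $s$ satisfies $s^2\ge\lambda T$. By (b), at most $\lambda T^2/s^2$ lamps with $s\le q_j(v)<2s$ differ between $z$ and $z'$. Each of them changes $S_{vv'}$ by at most $4s$. Their total contribution is at most
\[
 \sum_s\frac{4\lambda T^2}{s}\ \le\ \frac{8\lambda T^2}{\tau}\ \le\ \frac{32\lambda R\ell}{\tau}\ \le\ 16\tau\ell .
\]
Altogether the change is at most $18\tau\ell/a=O(\sqrt\lambda\,h^{3/7})\,\ell$. This is at most $2\lambda h^{3/7}\ell$ for large $r$. \qed
\end{proof}

\begin{lemma}\label{lem:small}
$|\E_v\ip{\nu_v}{D_v}|=o(ph)$.
\end{lemma}
\begin{proof}
Put $\Lambda=2\lambda h^{3/7}$. Let $v$ be good and $v'\sim v$, and place the function $C_{vv'}$ on both fibres, over $v$ and over $v'$. By Lemmas~\ref{lem:cap} and~\ref{lem:extend}, it extends to some $f\in\mathcal F_v\cap\mathcal F_{v'}$ of slope at most $\Lambda$. Apply~\eqref{eq:edge} to $f/\Lambda$, and apply~\eqref{eq:fibre} at both $v$ and $v'$. We obtain
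\[
 |\ip{\nu_v-\nu_{v'}}{C_{vv'}}|\le\Lambda\,(K+N_v+N_{v'}).
\]
If $v$ is bad, the left-hand side is at most $2\lambda h^3$.

Write $\E_{v\sim v'}$ for the average over ordered pairs of neighbours. Since $B$ is regular, each endpoint is uniformly distributed. Lemmas~\ref{lem:good} and~\ref{lem:local} now give
\begin{equation}\label{eq:edges}
 \big|\E_{v\sim v'}\ip{\nu_v-\nu_{v'}}{C_{vv'}}\big|\ \le\ 5\Lambda K+2\lambda h^{-2}
 \ =\ 10h/\lambda^2+o(1)\ =\ o(ph).
\end{equation}
On the other hand, $C_{v'v}=-C_{vv'}$, and so
\[
 \E_{v\sim v'}\ip{\nu_v-\nu_{v'}}{C_{vv'}}
 =2\,\E_v\Big\langle\nu_v,\ \frac1\Delta\sum_{v'\sim v}C_{vv'}\Big\rangle .
\]
Replace the inner average by $D_v$. For good $v$, this changes the inner product by at most $h^2\cdot h^{-2}=1$, by (a). For bad $v$, it changes it by at most $2\lambda h^3$. Hence the right-hand side equals $2\,\E_v\ip{\nu_v}{D_v}+O(1)$. Together with~\eqref{eq:edges}, this proves the lemma. \qed
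\end{proof}

Lemmas~\ref{lem:ends} and~\ref{lem:small} contradict each other for large $r$. So no $K$-rule exists, which proves Theorem~\ref{thm:gap} and with it Theorem~\ref{thm:main}.

\section{Doubling spaces and earthmover relaxations}\label{sec:cons}

Suppose that every ball of $X$ can be covered by $\kappa$ balls of half the radius. Lee and Naor~\cite{LN} showed that Banach-valued Lipschitz maps then extend from $X$ with a loss of $O(\log\kappa)$. An $n$-point space has this property with $\kappa=n$. So Theorem~\ref{thm:main} shows that their bound cannot be lowered to $(\log\kappa)^{\alpha}$ for any $\alpha<4/7$.

The instance also separates the two standard relaxations of $0$-extension from each other. In this problem we are given a metric on the terminals $X$ and nonnegative weights on the pairs of a set $Y\supseteq X$. The \emph{metric relaxation} minimizes the weighted sum of distances over all semimetrics on $Y$ that extend the terminal metric. The \emph{earthmover relaxation}~\cite{CKNZ} minimizes the same sum over semimetrics of the form $\mathrm{W}_1(\mu_y,\mu_{y'})$. Here the $\mu_y$ are probability measures on $X$, with $\mu_x=\delta_x$ for terminals, and $\mathrm{W}_1$ is the transportation distance.

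\begin{corollary}
There are instances with at most $n$ terminals in which the value of the earthmover relaxation is at least $(\log n)^{4/7-o(1)}$ times that of the metric relaxation.
\end{corollary}
\begin{proof}
Take $X\subseteq Y$ as in Theorem~\ref{thm:gap}. No feasible family $(\mu_y)$ is a $K$-rule, so each has a pair with $\mathrm{W}_1(\mu_y,\mu_{y'})>K\,d(y,y')$. These families form a compact convex set, on which $\mathrm W_1(\mu_y,\mu_{y'})$ is convex and continuous. By the minimax theorem, there is one distribution $\pi$ on pairs of distinct points under which $\mathrm{W}_1(\mu_y,\mu_{y'})/d(y,y')$ has mean at least $K$ for every family. Give the pair $\{y,y'\}$ the weight $\pi(y,y')/d(y,y')$. Then the earthmover relaxation has value at least $K$, while $d$ itself is a solution of value $1$ to the metric relaxation. \qed
\end{proof}

\section{Conclusions}

Extending a Banach-valued Lipschitz map from $n$ points can cost more than $\sqrt{\log n}$, by a power of $\log n$. The main remaining question is the true exponent. Our argument needs $KL$ to be below the girth of the base, and so the switch edges must be much shorter than the base edges. Could a construction with several levels of base edges avoid this loss?

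Our target is the transportation norm of the terminal metric, which is the hardest target for the given instance. The proof does not address the more restricted targets that govern vertex flow sparsifiers. It would be interesting to know whether the exponent $1/2$ can be passed there as well.

\appendix
\section{Choosing the lift}

We prove Lemma~\ref{lem:good}. Besides Hoeffding's inequality, we use the Varopoulos--Carne bound~\cite{Carne}. If a Markov chain $P$ moves along the edges of a graph and is reversible with respect to weights $\pi$, then
\[
 P^t(x,y)\le2\sqrt{\pi(y)/\pi(x)}\ \exp\big(-\mathrm{dist}(x,y)^2/2t\big).
\]

For each edge of $\Gamma$ and each lamp, choose $\alpha$ and $\alpha'$ independently and uniformly among the permutations that preserve $q$. Then $\sigma=\alpha'\circ\mathrm{rev}\circ\alpha$ and $\sigma^{-1}$ have the same distribution. For any fixed dart $\omega$, the depth $q(\sigma(\omega))$ has distribution $P(q(\omega),\cdot)$.

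Fix a node $v=(\gamma,\omega)$. Walks from $v$ in $B$ correspond to walks from $\gamma$ in $\Gamma$, and the ball of radius $h$ around $\gamma$ is a tree. Along any path from $\gamma$ in this tree, the depth of each lamp follows the chain $P$. Different lamps are independent, and so are the $\Delta$ edges at $\gamma$. It suffices to show that $v$ is bad with probability at most $h^{-5}$.

\paragraph{Property (a).} Fix $z$ and an edge at $\gamma$, and let $v'$ be the corresponding neighbour of $v$. The variable $S_{vv'}(z)$ is a sum of $h$ independent terms in $[-r,r]$. By~\eqref{eq:flow} its mean is $D_v(z)$, which lies in $[-h,h]$. Since $hr^2=h^2$, Hoeffding's inequality gives
\[
 \Pr\big[\,|S_{vv'}(z)|>\lambda h\,\big]\le2e^{-(\lambda-1)^2/2}.
\]
As $|S_{vv'}(z)|\le hr$, the mean of $C_{vv'}(z)$ is within $2hr\,e^{-(\lambda-1)^2/2}\le h^{-2}/2$ of $D_v(z)$.

The $\Delta$ variables $C_{vv'}(z)$ are independent and lie in $[-\lambda h,\lambda h]$. Their average differs from its mean by more than $h^{-2}/2$ with probability at most $2\exp(-\Delta/(8\lambda^2h^6))$. Summing over $z$, we find that (a) fails with probability at most $2^{h+1}\exp(-h^4/(8\lambda^2))$.

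\paragraph{Property (b).} Fix $T$ and $s\le r$ with $s^2\ge\lambda T$. Then $T\le h/\lambda$. It is enough to consider walks of exactly $T$ steps, and there are $\Delta^T$ of them. Fix one, and fix a lamp with $q_j(v)\ge s$.

The walk visits at most $h$ nodes other than $v$, each at distance at most $T$ from $v$. Apply the Varopoulos--Carne bound with the dart counts as weights. It shows that the walk visits a site of the lamp with probability at most $2h\sqrt r\,e^{-s^2/2T}$.

Let $m=\lfloor\lambda T^2/s^2\rfloor+1$. By independence, the probability that this happens for at least $m$ such lamps is at most
\[
 \big(2h^2\sqrt r\,e^{-s^2/2T}\big)^m\ \le\ e^{-ms^2/4T}\ \le\ e^{-\lambda T/4}.
\]
The first inequality holds because $s^2/4T\ge\lambda/4\ge\ln(2h^2\sqrt r)$ for large $r$. Also $\Delta^Te^{-\lambda T/4}\le e^{-\lambda/8}$ for large $r$. Summing over $T$ and $s$, we find that (b) fails with probability at most $hr\,e^{-\lambda/8}$.

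\medskip
Since $\lambda=(\ln h)^2$, the two failure probabilities add up to less than $h^{-5}$ for large $r$. So the expected fraction of bad nodes is at most $h^{-5}$, and some choice of permutations achieves this. \qed

\end{document}
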